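# On the Dolbeault lemma in a Banach space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dolbeault lemma for $C^\infty$-smooth Banach valued forms fails in every infinite dimensional Banach space, including $l_1$. The failure occurs in degree one or two, with values in one fixed separable reflexive space. Hence the Dolbeault isomorphism theorem for Banach bundles holds only in finite dimensions, and only there can the scalar $\bar\partial$-complex have continuous linear solution operators. Further, we show that a Banach lattice, or an $l_p$-sum of infinitely many copies of a Banach space, satisfies the lemma in degree one precisely when it is an $\mathcal L_1$-space.

## Introduction

We consider three questions about the $\bar\partial$-complex of a complex Banach space $X$.

The first is whether the complex can be locally exact when $\dim X=\infty$. Lempert [L2] proved that in $l_1$ closed Lipschitz $(0,1)$-forms are exact on balls, and noted that this remains true for vector valued forms. Defant and Zerhusen [DZ] extended local solvability to $\mathcal L_1$-spaces. On the negative side, Coeuré and Lempert gave examples of finite smoothness in $l_p$, $p$ an integer; see [L2]. From these Patyi [P1] built particular spaces that carry a closed, nowhere exact, $C^\infty$-smooth scalar $(0,1)$-form. We show that once Banach valued forms are admitted, every space fails. There is a separable reflexive space $Y$ such that *on every infinite dimensional $X$ some closed $C^\infty$-smooth $Y$-valued form of type $(0,1)$ or $(0,2)$ is not locally exact* (Theorem 1.1). On $l_1$ the form has type $(0,2)$.

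The second question, raised in [P1], is whether the Dolbeault isomorphism holds in some infinite dimensional space. The sheaf cohomology of holomorphic Banach bundles is well understood. In particular, its higher groups vanish on pseudoconvex open sets in spaces with a Schauder basis [L3, P2]. It follows from Theorem 1.1 that in no infinite dimensional space do smooth forms compute this cohomology, even for trivial bundles. It also follows that the scalar equations cannot be solved in all degrees by continuous linear formulas.

The third question, from the introduction of [L2], is what distinguishes $l_1$. We prove that among Banach lattices, and among $l_p$-sums of infinitely many copies of an arbitrary space, local solvability for $Y$-valued $(0,1)$-forms characterizes the $\mathcal L_1$-spaces (Theorem 1.2). So $l_1$ is the only infinite dimensional space with an unconditional basis in which the vector valued form of Lempert's theorem holds.

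The proof of Theorem 1.1 rests on a dichotomy. In Section 3 we show that solvability in degree one gives projections from smooth to holomorphic functions, and that these force $X$ to contain uniformly complemented copies of $l_1^n$. A related problem, projecting Lipschitz functions onto polynomials, was studied by Hájek and Russo [HR]. In Section 4 we show that these copies of $l_1^n$ obstruct solvability in degree two. In both sections we assemble the form by condensation of singularities, as in [P1].

Our examples use vector values in an essential way, and we do not decide whether each individual closed scalar $(0,2)$-form on $l_1$ is locally exact. Nor do we know whether Theorem 1.2 holds for arbitrary $X$.

## Notation

All Banach spaces are complex, and smooth means $C^\infty$-smooth. For forms and the operator $\bar\partial$ see [L1, L2]. *Closed* means $\bar\partial$-closed, and *exact* means $\bar\partial$ of a smooth form. We write $B(a,r)$ for open balls and $B(r)=B(0,r)$. For a function or form $u$ put
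$$\|u\|_{m,r}=\max_{k\le m}\ \sup_{B(r)}\|D^ku\|,$$
where $D^k$ is the real Fréchet derivative. Each derivative of a smooth map is bounded near any given point, but the neighborhood may depend on the order.

Fix a sequence of finite dimensional spaces in which every finite dimensional normed space occurs infinitely often up to 2-isomorphism. Throughout, $Y$ is its $l_2$-sum, a separable reflexive space of the kind introduced by Johnson [J].

We say that $X$ *contains uniformly complemented $l_1^n$* if there are operators $\pi_n:X\to l_1^n$ and $\sigma_n:l_1^n\to X$, $n\ge1$, with
$$\pi_n\sigma_n=\mathrm{id},\qquad\|\pi_n\|\le1,\qquad\sup_n\|\sigma_n\|<\infty.$$
We call $X$ an *$\mathcal L_1$-space* if, for some $\lambda$, each finite dimensional subspace lies in one that is $\lambda$-isomorphic to some $l_1^N$. This holds if and only if $X^*$ is injective [LR].

Fix a smooth radial $\theta:\mathbb C\to[0,1]$ with $\theta(t)=0$ for $|t|\le1$ and $\theta(t)=1$ for $|t|\ge2$. For $0<h\le1$ split $t\in\mathbb C$ into a large and a small part,
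$$L_h(t)=t\,\theta(t/h),\qquad S_h(t)=t-L_h(t).$$
Both are odd and at most $|t|$ in modulus, and $|S_h|\le2h$. Their derivatives of order $k\ge1$ are at most $C_kh^{1-k}$.

## 1. Non-solvability

**Theorem 1.1.** *Let $X$ be an infinite dimensional Banach space. There are $q\in\{1,2\}$ and a smooth closed $Y$-valued $(0,q)$-form $f$ on $X$ that is not exact on any neighborhood of $0$. If $X$ is separable, $f$ can be chosen so that it is not exact on any nonempty open set.*

**Theorem 1.2.** *Let $X$ be a Banach lattice, or the $l_p$-sum ($1\le p<\infty$) or $c_0$-sum of infinitely many copies of a Banach space. Then all smooth closed $Y$-valued $(0,1)$-forms on open subsets of $X$ are locally exact if and only if $X$ is an $\mathcal L_1$-space.*

*Proof of Theorems 1.1 and 1.2.* If $X$ contains uniformly complemented $l_1^n$, Theorem 1.1 follows from Theorem 4.1. Otherwise it follows from Theorem 3.1(a).

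In Theorem 1.2, sufficiency is Proposition 2.3. Necessity for lattices and $l_1$-sums is Theorem 3.1(b),(c). The remaining sums, if nonzero, contain a complemented copy of $l_p$, $p>1$, or of $c_0$. We then pull back the form of Theorem 3.1(b) by the projection. ∎

Let $\mathcal O^Y$ be the sheaf of germs of holomorphic $Y$-valued functions.

**Corollary 1.3.** *Let $X$ and $q$ be as in Theorem 1.1.*

(a) *$H^{0,q}_{\bar\partial}(\Omega,Y)\ne0$ for every nonempty open $\Omega\subset X$.*

(b) *There is no system of isomorphisms $H^q(\Omega,\mathcal O^Y)\to H^{0,q}_{\bar\partial}(\Omega,Y)$, for $\Omega\subset X$ open, that commutes with restrictions.*

(c) *Let $U$ be an open neighborhood of $0$. There is no linear map $T$ from smooth closed scalar $(0,q)$-forms on $X$ to smooth $(0,q-1)$-forms on $U$ such that $\bar\partial Tg=g|_U$ and $T$ is continuous from the topology of uniform convergence of all derivatives on compact sets to that of pointwise convergence.*

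*Proof.* For (a), translate $f$. For (b), note that a sheaf cohomology class of positive degree vanishes near each point, while the class of $f$ does not.

Suppose $T$ as in (c) exists. Regard forms on $U$ as functions of $z\in U\times X^{q-1}$, and define $w(z)\in Y^{**}=Y$ by $y^*(w(z))=T(y^*\circ f)(z)$. The functionals
$$y^*\mapsto D^k(y^*\circ w)(z)(\xi_1,\dots,\xi_k)$$
are pointwise limits of difference quotients, so they belong to $Y$. If $z$ runs through a convergent sequence and the $\xi_i$ stay bounded, these functionals are pointwise bounded, hence bounded in norm. Thus all weak derivatives of $w$ are locally bounded, and $w$ is smooth by Taylor's formula. Then $\bar\partial w=f$ on $U$, a contradiction. ∎

If $X$ has a Schauder basis and $\Omega\ne\emptyset$ is pseudoconvex, then $H^q(\Omega,\mathcal O^Y)=0$ by [P2, Theorem 1.2]. In this case the two groups in (b) are not even abstractly isomorphic.

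## 2. Estimates

The results of this section are essentially those of [L2] and [DZ]. We include short proofs of the vector valued versions that we need.

Let $d\zeta$ be normalized Haar measure on the unit circle $\mathbb T$. For $g$ smooth near the closed unit disc, Stokes' formula gives
$$\int_{\mathbb T}g(\zeta)\bar\zeta\,d\zeta-g_\zeta(0)=\frac1\pi\int_{|\zeta|<1}\frac{g_{\bar\zeta}(\zeta)-g_{\bar\zeta}(0)}{\zeta^2}\,dA.$$
So if $u$ is smooth and $\|D\bar\partial u\|\le K$ on the disc $\{x+\zeta\xi:|\zeta|\le1\}$, then
$$\Big\|\int_{\mathbb T}u(x+\zeta\xi)\bar\zeta\,d\zeta-\partial u(x)\xi\Big\|\le2K\|\xi\|^2.\tag{2.1}$$

**Proposition 2.1.** *A smooth Banach valued function $u$ on a ball $B(r)$ satisfies*
$$\|u\|_{m,r/2}\le C\big(\|u\|_{0,r}+\|\bar\partial u\|_{m,r}\big),$$
*where $C$ depends only on $m$ and $r$.*

*Proof.* Formula (2.1) with $\|\xi\|=r/4m$ bounds $Du$ on $B(r-r/2m)$ in terms of $\|u\|_{0,r}$ and $\|\bar\partial u\|_{1,r}$. Apply the same argument to the directional derivatives of $u$, and continue for $m$ steps. ∎

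**Proposition 2.2.** *Let $f$ be a smooth closed Banach valued $(0,1)$-form on $B(r)\subset l_1^N$. Then $\bar\partial u=f$ has a smooth solution on $B(r/4)$ with $\|u\|_{0,r/4}\le C\|f\|_{1,r}$, where $C$ depends only on $r$.*

*Proof.* We may assume $r=5/4$ and $\|f\|_{1,r}\le1$. By the finite dimensional theory there is a smooth solution $v$ near the closed unit ball. For $d\ge1$ and $\|x^k\|\le1$ put
$$V_d(x^1,\dots,x^d)=\frac{d^d}{d!}\int_{\mathbb T^d}v\Big(\frac1d\sum_k\zeta_kx^k\Big)\bar\zeta_1\cdots\bar\zeta_d\,d\zeta,$$
and define a holomorphic polynomial by
$$P_d(x)=\sum x_{i_1}\cdots x_{i_d}V_d(e_{i_1},\dots,e_{i_d}).$$
By (2.1), $V_d$ is within $2e^d/d^2$ of a linear map in each variable. Expanding one variable at a time in the basis, we get $\|V_d(x,\dots,x)-P_d(x)\|\le4e^d$ for $\|x\|\le1$.

Fix such an $x$. By the Cauchy–Pompeiu formula, on $|\zeta|\le1$ the function $v(\zeta x)$ differs by at most 2 from a continuous function that is holomorphic inside, say $\sum_{d\ge0}a_d\zeta^d$. Hence $\|v(0)-a_0\|\le2$ and $\|V_d(x,\dots,x)-a_d\|\le2e^d$. Therefore $h=v(0)+\sum_{d\ge1}P_d$ converges uniformly on $B(1/3)$, and there
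$$\|v-h\|\le4+6\sum_{d\ge1}(e/3)^d.$$
Take $u=v-h$. ∎

**Proposition 2.3.** *On an open subset of an $\mathcal L_1$-space, a smooth closed $(0,1)$-form $f$ with values in a dual Banach space is locally exact.*

*Proof.* We work near $0$, and choose $r$ with $\|f\|_{1,r}<\infty$. The space is the union of a directed family of subspaces $F$, each $\lambda$-isomorphic to some $l_1^N$. Proposition 2.2 gives uniformly bounded solutions $u_F$ on $F\cap B(r/4\lambda)$. By Proposition 2.1, their derivatives of any given order are bounded near any point $a$ of this ball, uniformly in $F\ni a$. Take the pointwise weak\* limit along an ultrafilter that refines the order. By Taylor's formula the limit is smooth, and it solves the equation. ∎

## 3. Forms of degree one

**Theorem 3.1.** *Suppose that one of the following holds.*

(a) *$X$ is infinite dimensional and does not contain uniformly complemented $l_1^n$.*

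(b) *$X$ is a Banach lattice that is not isomorphic to a space $L_1(\mu)$.*

(c) *$X=l_1(Z)$, where $Z$ is not an $\mathcal L_1$-space.*

*Then for any countable set $E\subset X$ there is a smooth closed $Y$-valued $(0,1)$-form on $X$ that is not exact near any point of $E$.*

A *cylinder function* is a smooth scalar function of finitely many elements of $X^*$. Consider the following statement about $X$.

$(P)$: *There are $m\ge1$, $r>0$ and $M$ such that every finite dimensional space $\mathcal U$ of cylinder functions admits a linear map $\Pi:\mathcal U\to\mathcal O(B(r))$ with $\|\Pi u\|_{0,r}\le M\|u\|_{m,1}$ for all $u\in\mathcal U$, and $\Pi u=u$ for entire $u\in\mathcal U$.*

**Proposition 3.2.** *If $(P)$ is false, then the conclusion of Theorem 3.1 holds.*

*Proof.* List $E$ as a sequence $(a_k)$ in which each point occurs infinitely often, and put $R_k=k+\|a_k\|$. Choose a space $\mathcal U_k$ that admits no $\Pi$ with
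$$m=k+1,\qquad r=1/(kR_k),\qquad M=4^k.$$
Norm $\mathcal U_k$ by adding a small multiple of a norm to the seminorm $\|\cdot\|_{k+1,1}$. If the multiple is small enough, there is still no $\Pi$, because pointwise limits of uniformly bounded holomorphic functions are holomorphic.

Let $\delta_k:X\to\mathcal U_k^*$ be evaluation, $\delta_k(x)u=u(x)$, and let $Y_k\subset\mathcal U_k^*$ be the annihilator of the entire functions in $\mathcal U_k$. The form
$$f_k=\bar\partial\big[\delta_k\big((x-a_k)/R_k\big)\big]$$
is closed and $Y_k$-valued, and $\|f_k\|_{k,k}\le1$. Identify the $Y_k$, up to 2-isomorphism, with distinct summands of $Y$. Then $f=\sum2^{-k}f_k$ is smooth and closed on $X$.

Suppose $\bar\partial v=f$ on a ball about $a\in E$. We may assume that $v$ is bounded there. Let $v_k$ be its $Y_k$-component. For large $k$ with $a_k=a$, the function
$$\Pi u(x)=u(x)-2^kv_k(a+R_kx)u$$
is holomorphic on $B(1/(kR_k))$, and it equals $u$ if $u$ is entire. The norm of $\Pi$ is $O(2^k)$, which is less than $4^k$ for large $k$. This contradicts the choice of $\mathcal U_k$. ∎

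We now draw consequences from $(P)$. The coordinates of an operator $A$ into $l_1$ or $l_1^n$ are denoted by $A_i$.

**Proposition 3.3.** *Assume $(P)$, put $d=m+1$, and let $1\le p,\lambda<\infty$. There is an $\eta=\eta(m,r,M,p,\lambda)>0$ with the following property. Let $(a_i,a_i^*)$ be a finite biorthogonal system with*
$$\|a_i\|\le\lambda,\qquad\sum_i|a_i^*(x)|^p\le\|x\|^p\quad(x\in X).$$
*Let $I_1,\dots,I_d$ be disjoint sets of indices, and let $t_i\ge0$ satisfy $\sum_{i\in I_k}t_i=1$ for each $k$. Then for some $k$ there is an operator $A:X\to l_1(I_k)$ with $\|A\|\le1$ and $\sum_{i\in I_k}t_i|A_i(a_i)|\ge\eta$.*

*Proof.* Apply $(P)$ to the span of the finitely many functions that occur below, and put $\Lambda(u)=D^d(\Pi u)(0)$. By the Cauchy estimates, this $d$-linear form satisfies
$$\|\Lambda(u)\|\le M(d/r)^d\|u\|_{m,1}.\tag{3.1}$$
For $i_1\in I_1,\dots,i_d\in I_d$ write
$$\prod_la_{i_l}^*=\prod_lS_h(a_{i_l}^*)+\sum_{k=1}^dL_h(a_{i_k}^*)\,v_k,\qquad v_k=\prod_{l<k}S_h(a_{i_l}^*)\prod_{l>k}a_{i_l}^*.$$
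Apply $\Lambda$ and evaluate at $(a_{i_1},\dots,a_{i_d})$. The left side gives 1. The first product on the right has $\|\cdot\|_{m,1}\le C_mh^{d-m}=C_mh$. Fix $h=h(m,r,M,\lambda)$ so that this product contributes at most $1/2$.

Now average over the indices with the weights $t_{i_1}\cdots t_{i_d}$. We find $k$, and indices $i_l$ for $l\ne k$, such that the functionals
$$A_i(x)=\Lambda\big(L_h(a_i^*)v_k\big)(a_{i_1},\dots,a_{i_{k-1}},x,a_{i_{k+1}},\dots,a_{i_d}),\qquad i\in I_k,$$
satisfy $\sum t_i|A_i(a_i)|\ge1/2d$.

At a point of $B(1)$, at most $h^{-p}$ indices have $|a_i^*(x)|\ge h$. So for $|\omega_i|\le1$ the norm $\|\sum\omega_iL_h(a_i^*)v_k\|_{m,1}$ is bounded in terms of $h,m,p$. By (3.1), $\|A\|$ is bounded in terms of $m,r,M,p,\lambda$. Dividing $A$ by this bound finishes the proof. ∎

We also need a standard selection argument.

**Proposition 3.4.** *Given $k$ and $\eta>0$, the following holds for large $n$. Let $A:X\to l_1^n$ have norm at most 1, and let $\|x_i\|\le1$ and $|A_i(x_i)|\ge\eta$ for $i\le n$. Then for some set $K$ of $k$ indices the operator $(A_i)_{i\in K}$ has a right inverse of norm at most $2/\eta$.*

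*Proof.* We have $\sum_{i\ne j}|A_i(x_j)|\le n$. For a random set $K$ of $k$ indices, the corresponding sum over $i,j\in K$ has mean at most $k(k-1)/(n-1)\le\eta/2$. So for some $K$ the matrix $(A_i(x_j))_{i,j\in K}$ has an inverse of norm at most $2/\eta$ on $l_1(K)$. ∎

*Proof of Theorem 3.1.* By Proposition 3.2 it suffices to show that $(P)$ excludes each of (a), (b), (c). Assume $(P)$.

(a) Fix $n$ and put $d=m+1$. By Dvoretzky's theorem applied to $X^*$, there are an operator $T:X\to l_2^{dn}$ of norm at most 1 and vectors $a_i$ with $\|a_i\|\le3$ and $Ta_i=e_i$. Apply Proposition 3.3 to the coordinates $a_i^*$ of $T$, with $p=2$, $|I_k|=n$ and $t_i=1/n$. At least $\eta n/6$ indices then satisfy $|A_i(a_i)|\ge\eta/2$. By Proposition 3.4, the identity of $l_1^k$ factors through $X$ with constant $12/\eta$ for every $k$. So (a) fails.

Note that for a given $k$ this argument needs only that $\dim X$ be large enough.

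(b) We use standard facts on lattices from [LT, 1.b, 1.f]. First, $X$ has a lower $p$-estimate for some $p<\infty$. Otherwise $X$ contains uniformly complemented copies of $l_\infty^N$. These inherit $(P)$ with uniform constants, by composing with the projections. By the proof of (a), the identities of the spaces $l_1^k$ then factor uniformly through spaces $l_\infty^N$. This is impossible, because the projection constants of $l_1^k$ are unbounded.

Suppose $X$ is not isomorphic to any $L_1(\mu)$. Then it has no lower 1-estimate. So for each $\gamma\ge1$ there are finitely many disjoint positive unit vectors $y_i$ and numbers $s_i\ge0$ with
$$\Big\|\sum s_iy_i\Big\|\le1,\qquad\sum s_i\ge d(\gamma+1).$$
Since $s_i\le1$, there are disjoint sets $I_1,\dots,I_d$ with $\sum_{I_k}s_i\ge\gamma$. Choose disjoint positive functionals $y_i^*$ of norm 1 that are biorthogonal to the $y_i$. As $X^*$ has the dual upper estimate, $\sum|y_i^*(x)|^p\le\lambda^p\|x\|^p$ with $\lambda$ independent of $\gamma$.

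Apply Proposition 3.3 with $a_i=\lambda y_i$, $a_i^*=y_i^*/\lambda$, and $t_i$ proportional to $s_i$ on each $I_k$. Averaging over signs, we obtain
$$\eta\le\frac\lambda\gamma\sum_{i\in I_k}|A_i(s_iy_i)|\le\frac\lambda\gamma\,\mathbb E\,\Big\|A\sum_{i\in I_k}\pm s_iy_i\Big\|\le\frac\lambda\gamma.$$
This is false for large $\gamma$. So (b) fails.

(c) Here we use tensor powers. Let $V\subset Z^*$ be finite dimensional, let $\pi:Z\to V^*$ be the natural map, and let $\Sigma$ be the unit sphere of $V^*$. Then $V\subset C(\Sigma)$ isometrically. Suppose that in the algebraic tensor product $C(\Sigma)\otimes Z$ we have
$$\sum_iv_i\otimes w_i=\sum_jb_j\otimes z_j,\qquad v_i\in V,\quad\|b_j\|\le1.\tag{3.2}$$
We claim that
$$\Big|\sum_iv_i(w_i)\Big|\le\frac2r\sum_j\|z_j\|.\tag{3.3}$$

Extend each $b_j$ to $V^*$ as a positively homogeneous function of degree one, and convolve it with a fixed even smooth probability density supported in the unit ball. Linear functions are unchanged by this, so (3.2) persists in $C^\infty(V^*)\otimes Z$. The new functions satisfy, for some $K\ge1$,
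$$|b_j(g)|\le1+\|g\|,\qquad\|D^kb_j(g)\|\le K(1+\|g\|)\quad(k\le m).$$

Let now $d$ be any positive integer. For $\varphi_1,\dots,\varphi_d$ in the span of the $v_i$ and $b_j$, define a cylinder function on $X=l_1(Z)$ by
$$u_\varphi(x)=\prod_{l=1}^dd^{-1}\varphi_l(d\,\pi x_l).$$
Take $\Pi$ for the span of these functions, and $\Lambda$ as in (3.1). Let $\iota_l:Z\to X$ be the inclusion of the $l$th summand. The expression $\Lambda(u_\varphi)(\iota_1y_1,\dots,\iota_dy_d)$ is linear in each $\varphi_l$ and in each $y_l\in Z$. It therefore defines a linear functional of $\bigotimes_l(\varphi_l\otimes y_l)$. We evaluate this functional on the $d$th tensor power of (3.2).

The left side gives $(\sum v_i(w_i))^d$, because $\Pi$ fixes entire functions. On the right side each $\varphi_l$ is one of the $b_j$. Since $\prod_{l\le d}(1+d\|x_l\|)\le2^d$ on $B(1)$, we then have $\|u_\varphi\|_{m,1}\le(Kd^2)^m(2/d)^d$. By (3.1),
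$$\Big|\sum_iv_i(w_i)\Big|^d\le M(Kd^2)^m\Big(\frac2r\sum_j\|z_j\|\Big)^d.$$
Taking $d$th roots and letting $d\to\infty$ proves (3.3).

By (3.3) and the Hahn–Banach theorem for the projective tensor norm, some operator $C(\Sigma)\to Z^*$ of norm at most $2/r$ is the identity on $V$. It extends with the same norm to the 1-injective space $C(\Sigma)^{**}$. Hence for any Banach space $W\supset Z^*$, some operator $W\to Z^*$ of norm at most $2/r$ is the identity on $V$. A pointwise weak\* cluster point of these operators, as $V$ increases, is a projection of $W$ onto $Z^*$. Thus $Z^*$ is injective, and $Z$ is an $\mathcal L_1$-space. So (c) fails. ∎

## 4. Forms of degree two

**Theorem 4.1.** *If $X$ contains uniformly complemented $l_1^n$, then some smooth closed $Y$-valued $(0,2)$-form on $X$ is not exact on any nonempty open set.*

A smooth solution would have two bounded derivatives on some ball, and any larger number of bounded derivatives on a smaller ball. We show that in $l_1^N$ these two bounds cannot be achieved together, uniformly in $N$.

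**Proposition 4.2.** *For each integer $c\ge3$ and each $0<r\le1$ there is an $\varepsilon\in(0,1)$ with the following property. Given $0<\rho\le r$ and $M$, there are $N$, a finite dimensional normed space $F$, and a smooth closed $F$-valued $(0,2)$-form $f$ on $l_1^N$ such that*
$$f=0\ \text{ on }B(\varepsilon),\qquad\|f\|_{c-1,1}\le1,$$
*and every smooth solution of $\bar\partial w=f$ on $B(r)$ satisfies $\|w\|_{2,r}+\|w\|_{c+2,\rho}\ge M$.*

It is essential that $\varepsilon$ does not depend on $\rho$ or $M$.

**4.1. Construction.** Put $s=r/8$ and $\varepsilon=(s/600)^3$. We shall choose a large integer $d$, and after it a large integer $n$. Put
$$\alpha=d^{-6c-6},\qquad\beta=d^{-2d},$$
$$L=L_\alpha,\qquad\psi=S_\alpha-S_\beta,\qquad S=S_\beta,\qquad\kappa(t)=\theta(2t/\beta).$$
Then $L(t)+\psi(t)+S(t)=t$ and $|\psi(t)|\le\min(|t|,2\alpha)$. The function $\kappa$ is even, and $\kappa=1$ wherever $\psi\ne0$.

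Let $N=dn+n^2$. On $l_1^N$ define the smooth functions
$$\nu(y)=\sum_i|L(y_i)|,\qquad\chi=1-\theta(\nu/\varepsilon).$$
Thus $\chi=1$ on $B(\varepsilon)$, and $\chi=0$ where $\nu\ge2\varepsilon$.

Let $\mathcal U$ be the finite dimensional space spanned by the products $\prod_{i\le N}g_i(y_i)$ with $g_i\in\{1,\kappa,L,\psi,S\}$. Give it the seminorm
$$\|u\|=\max_{k\le c}\ \sup_{\nu(y)<3\varepsilon}e^{-d\|y\|}\|D^ku(y)\|,$$
and let $\mathcal U'$ be the normed space of linear functionals that are bounded for this seminorm. The group $G$ generated by permutations and sign changes of the coordinates preserves $\nu$, $\mathcal U$ and the seminorm.

**4.2. The obstruction.**

**Proposition 4.3.** *Let $0<\rho\le s$. If $d$, and then $n$, are large enough, there is no smooth map $\mu:B(s)\to\mathcal U'$ such that*
$$\mu(x)P=\chi(x)P(x)\quad\text{for all entire }P\in\mathcal U,\tag{4.1}$$
$$\|\mu\|_{2,s}\le6^d,\qquad\|\mu\|_{c+2,\rho}\le6^d.\tag{4.2}$$

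*Proof.* Below, $C$ denotes constants that depend only on $c,s,\rho$. The symbols $O$ and $o$ refer to $n\to\infty$ with $d$ fixed, and are uniform in $\mu$.

Suppose $\mu$ exists. Replace $\mu(x)u$ by the average of $\mu(\gamma x)(u\circ\gamma^{-1})$ over $\gamma\in G$. This preserves (4.1) and (4.2), so we may assume that
$$\mu(\gamma x)u=\mu(x)(u\circ\gamma),\qquad\gamma\in G.\tag{4.3}$$

Partition the coordinates into blocks $I_1,\dots,I_d$ of size $n$ and a spare block $J$ of size $n^2$. Write $y_I$ for the restriction of $y$ to $I$, and $g[I](y)=\sum_{i\in I}g(y_i)$. The norm of a real multilinear form on $l_1^N$ is attained at unimodular multiples of basis vectors. Hence, for $g\in\{L,\psi,S\}$ and $1\le k\le c$,
$$|g[I](y)|\le\|y_I\|,\qquad\|D^kg[I]\|\le C\beta^{-k}.\tag{4.4}$$
For $g=L$ or $g=S_\alpha$ the same holds with $\alpha$ in place of $\beta$. We shall also use that a derivative of order at most $c$ of a product of $d$ factors is a sum of at most $d^c$ terms, each with at most $c$ differentiated factors.

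Put
$$x=\frac s{2dn}\sum_{i\notin J}e_i,\qquad P(y)=\prod_{l=1}^d\ \sum_{i\in I_l}y_i.$$
For a word $g=(g_1,\dots,g_d)$ in the letters $L,\psi,S$, put $u_g=\prod_lg_l[I_l]$. Then $P=\sum_gu_g$, and $\|u_g\|=O(1)$ by (4.4). For large $n$ we have $\nu(x)=0$, so (4.1) gives
$$\sum_g\mu(x)u_g=(s/2d)^d.\tag{4.5}$$
In every word some letter occurs at least $d/3$ times. We estimate the three kinds of words separately.

$1^\circ$ *Words with at least $d/3$ letters $L$.* Group these words by the set $A$ of positions of $L$. The sum of a group is
$$u_A=\prod_{l\in A}L[I_l]\prod_{l\notin A}S_\alpha[I_l].$$
Since $t\le e^t$,
$$|L[I_l]|\le\frac\varepsilon d\,e^{d\nu(y_{I_l})/\varepsilon},\qquad|S_\alpha[I_l]|\le\frac1d\,e^{d\|y_{I_l}\|}.$$
The seminorm involves only points with $\nu<3\varepsilon$, so
$$\|u_A\|\le Cd^{2c}\alpha^{-c}\,d^{-d}e^{3d}\varepsilon^{d/3}.$$
There are at most $2^d$ sets $A$, and $12e^3\varepsilon^{1/3}<0.41\,s$. By (4.2), these words together contribute to (4.5) at most $Cd^C(0.41\,s/d)^d$ in modulus.

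$2^\circ$ *Words with at least $d/3$ letters $\psi$.* We show that
$$|\mu(x)u_g|\le C^dd^{-2d}+o(1).\tag{4.6}$$
For a block $I=I_l$ put
$$\tilde\psi[I]=\sum_{i\in I}\psi(y_i)\prod_{j\in I\setminus\{i\}}(1-\kappa(y_j)).$$
At each point at most one term is nonzero, so $|\tilde\psi[I]|\le2\alpha$. Moreover, with all indices in $I$,
$$\psi[I]-\tilde\psi[I]=\sum_j\kappa(y_j)\sum_{i\ne j}\psi(y_i)\prod_{k<j,\ k\ne i}(1-\kappa(y_k)).\tag{4.7}$$
Differentiating in coordinate directions, we see that $\tilde\psi[I]$ and the inner sums in (4.7) have $k$th derivatives at most $C\beta^{-k}(1+\|y_I\|)$ for $0\le k\le c$.

Let $\tilde u_g$ arise from $u_g$ by replacing every factor $\psi[I_l]$ by $\tilde\psi[I_l]$. Since $\prod_l(1+\|y_{I_l}\|)\le e^{\|y\|}$ and $\beta^{-c}\alpha^{d/3}=d^{-2d}$, we have
$$\|\tilde u_g\|\le Cd^c\beta^{-c}(2\alpha)^{d/3-c}\le C^dd^{-2d}.$$
It remains to show that $\mu(x)(u_g-\tilde u_g)=o(1)$.

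Replace the factors one at a time and use (4.7). This writes $u_g-\tilde u_g$ as a sum of at most $dn$ functions $\kappa(y_j)v\in\mathcal U$. Here $j\notin J$, the function $v$ depends neither on $y_j$ nor on $y_J$, and both $\|\kappa(y_j)v\|$ and $\|\kappa[J]v\|$ are $O(1)$.

For such a function put $x'=x-x_je_j$ and
$$\varphi(t)=\mu(x'+te_j)\big(\kappa(y_j)v\big),\qquad t\text{ real}.$$
By (4.3), $\varphi$ is even. The first bound in (4.2) then gives $\varphi(x_j)=\varphi(0)+O(n^{-2})$. Transposing $j$ with any index in $J$ fixes both $x'$ and $v$. So (4.3) also gives
$$\varphi(0)=n^{-2}\mu(x')\big(\kappa[J]v\big)=O(n^{-2}).$$
Thus $\mu(x)(u_g-\tilde u_g)=O(1/n)$, which proves (4.6).

$3^\circ$ *Words with at least $d/3$ letters $S$.* We prove (4.6) for these words too. Put $m=c+1\le d/3$. We may assume that $g_1=\dots=g_m=S$. For $t\in[0,1]^d$, let $x(t)$ arise from $x$ by multiplying the block $I_l$ by $t_l$, and put $\Phi(t)=\mu(x(t))u_g$. We claim that, uniformly in $t$,
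$$\Phi(t)=t_1\cdots t_d\,\mu(x)u_g+O(1/n).\tag{4.8}$$

To see this, let $\gamma\in G$ multiply the coordinates by independent random signs, with mean $t_l$ on $I_l$. Since the $g_l$ are odd, (4.3) gives
$$\mathbb E\,\mu(\gamma x)u_g=t_1\cdots t_d\,\mu(x)u_g.$$
Now replace the signs by their means one at a time, as in Lindeberg's method. By Taylor's formula and the first bound in (4.2), each of the $dn$ replacements changes the expectation by $O(n^{-2})$. This proves (4.8).

On $[0,\rho]^d$ the derivatives of $\Phi$ of order at most $m+1$ are $O(1)$, by the second bound in (4.2). Let $t^0$ have its first $m$ entries equal to $0$ and the others equal to $\rho$. Take the mixed difference quotient of (4.8) in $t_1,\dots,t_m$ at $t^0$, with step $n^{-1/(m+1)}$. We get
$$\partial_{t_1}\cdots\partial_{t_m}\Phi(t^0)=\rho^{d-m}\mu(x)u_g+O\big(n^{-1/(m+1)}\big).\tag{4.9}$$

The left side of (4.9) is $(s/2d)^m$ times an average of numbers $\ell(u_g)$, where
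$$\ell=D^m\mu(x(t^0))(e_{i_1},\dots,e_{i_m}),\qquad i_l\in I_l,\qquad\|\ell\|\le6^d.$$
Let $l\le m$ and $j\in I_l\setminus\{i_l\}$. Changing the sign of the $j$th coordinate fixes $x(t^0)$ and $e_{i_1},\dots,e_{i_m}$. So by (4.3), $\ell$ annihilates every function in $\mathcal U$ that is odd in $y_j$. Expanding the first $m$ factors of $u_g$, we find that $\ell(u_g)=\ell(u')$, where
$$u'=\prod_{l\le m}S(y_{i_l})\prod_{l>m}g_l[I_l].$$
We have $\|D^kS\|\le C\beta^{1-k}$ for $0\le k\le c$. With (4.4) this gives $\|u'\|\le Cd^c\beta^{m-c}=Cd^c\beta$. Now (4.9) yields
$$|\mu(x)u_g|\le Cd^c(6/\rho)^d\beta+o(1),$$
which implies (4.6).

There are $3^d$ words. So (4.5) and $1^\circ$–$3^\circ$ give
$$(s/2d)^d\le Cd^C(0.41\,s/d)^d+C^dd^{-2d}+o(1).$$
For large $d$ the first two terms on the right add up to less than half of the left side. For large $n$ we then have a contradiction. ∎

*Proof of Proposition 4.2.* Decreasing $\rho$ only strengthens the statement, so assume $\rho\le\varepsilon$. Where $\nu(y)<3\varepsilon$, let $\delta(y)\in\mathcal U'$ be evaluation at $y$. The map $\delta$ is smooth, and $\|D^k\delta(y)\|\le e^{d\|y\|}$ for $k\le c$. The form $\bar\partial\delta$ takes values in the annihilator $F\subset\mathcal U'$ of the entire functions in $\mathcal U$.

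The derivatives of $\chi$ up to order $c$ are bounded by a polynomial in $d$, uniformly in $n$. So $\chi\delta$, $\chi\bar\partial\delta$ and $\bar\partial\chi\wedge\bar\partial\delta$, extended by zero, are smooth on $l_1^N$, and for large $d$ each has $\|\cdot\|_{c-1,1}\le3^d$. Put
$$f=3^{-d}\,\bar\partial(\chi\bar\partial\delta)=3^{-d}\,\bar\partial\chi\wedge\bar\partial\delta.\tag{4.10}$$
This form is closed and $F$-valued, it vanishes on $B(\varepsilon)$, and $\|f\|_{c-1,1}\le1$.

Suppose that $\bar\partial w=f$ on $B(r)$ and $\|w\|_{2,r}+\|w\|_{c+2,\rho}<M$. Then $3^dw-\chi\bar\partial\delta$ is a closed $F$-valued $(0,1)$-form. By Propositions 2.2 and 2.1, it equals $\bar\partial v$ on $B(s)$ for an $F$-valued function $v$ with $\|v\|_{2,s}\le C3^d$. Here and below $C$ is independent of $d$ and $n$.

The map $\mu=\chi\delta+v$ satisfies (4.1), and $\|\mu\|_{2,s}\le C3^d$. On $B(\rho)$ we have $\chi=1$, so $\bar\partial\mu=3^dw$ there. Proposition 2.1 gives $\|\mu\|_{c+2,\rho/2}\le C3^d$. For large $d$, and then large $n$, this contradicts Proposition 4.3 applied with $\rho/2$. ∎

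**4.3. Condensation.** To combine these forms we need projections that tend to zero pointwise.

**Proposition 4.4.** *If $X$ contains uniformly complemented $l_1^n$, the operators $\pi_n$ can be chosen so that $\|\pi_nx\|\to0$ for every $x\in X$.*

*Proof.* Call a sequence $J=(J_n)$ of sets $J_n\subset\{1,\dots,n\}$ a *selection* if $\sup_n|J_n|=\infty$. Write $J'\prec J$ if $J'_n\subset J_n$ for all large $n$. The quantity
$$p(J)=\sup_{\|x\|\le1}\ \limsup_n\|(\pi_nx)_{J_n}\|$$
is monotone in $J$. If $p(J)=0$ for some $J$, we obtain the required operators by passing to a subsequence and to coordinates in $J_n$.

Suppose that $p$ never vanishes. By a diagonal argument, every decreasing sequence of selections has a lower bound. So there are $J^0$ and $\eta>0$ such that $p(J)>\eta$ for all $J\prec J^0$. We choose inductively selections $J^j$, with $J^j_n\subset J^{j-1}_n$ for all $n$, and vectors $x_j$ with $\|x_j\|\le1$, such that
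$$\big\|(\pi_nx_j)_{J_n^{j-1}\setminus J_n^j}\big\|>\eta/2\qquad\text{whenever }J_n^j\ne\emptyset.$$
To do this, first restrict to a subsequence along which $|J_n^{j-1}|\to\infty$. Then choose $x_j$ and a further subsequence along which $\|(\pi_nx_j)_{J_n^{j-1}}\|>\eta$. For these $n$, let $J_n^j$ consist of the $\lfloor|J_n^{j-1}|/2\rfloor$ indices in $J_n^{j-1}$ at which $\pi_nx_j$ is smallest in modulus. For all other $n$ let $J_n^j=\emptyset$.

Given $k$, take $n$ with $J_n^k\ne\emptyset$. The sets $J_n^{j-1}\setminus J_n^j$, $j\le k$, are disjoint. So there are functionals $A_1,\dots,A_k$ with $\sum_j|A_j(x)|\le\|x\|$ and $A_j(x_j)\ge\eta/2$. Taking a weak\* cluster point as $k\to\infty$, we get an operator $A:X\to l_1$ with $\|A\|\le1$ and $A_j(x_j)\ge\eta/2$ for all $j$.

By Proposition 3.4, for each $k$ there is a set $K$ of $k$ indices, all greater than $k$, such that $(A_j)_{j\in K}$ has a right inverse of norm at most $4/\eta$. These operators tend to zero pointwise. ∎

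*Proof of Theorem 4.1.* Let $(c_k)$ be a sequence of integers $\ge3$ that takes each such value infinitely often. Apply Proposition 4.2 with
$$c=c_k,\qquad r=1/c_k,\qquad\rho=1/(kc_k),\qquad M=4^k.$$
We get forms $f_k$ on $l_1^{N_k}$ with values in spaces $F_k$. Each $f_k$ vanishes on a ball $B(\varepsilon(c_k))$ whose radius depends only on $c_k$.

By Proposition 4.4 there are operators $\pi_k:X\to l_1^{N_k}$ of norm at most 1, with right inverses $\sigma_k$ of norm at most some $\lambda$, such that $\|\pi_kx\|\to0$ for all $x$. Identify the $F_k$, up to 2-isomorphism, with distinct summands of $Y$, and put
$$f=\sum_k2^{-k}\pi_k^*f_k.$$

We check that $f$ is smooth. Fix $a\in X$ and $m\ge3$, and let $\varepsilon_0=\min_{3\le c\le m}\varepsilon(c)$. For large $k$, $\pi_k$ maps $B(a,\varepsilon_0/2)$ into $B(\varepsilon_0)$. For such $k$, the form $\pi_k^*f_k$ vanishes on $B(a,\varepsilon_0/2)$ if $c_k\le m$. If $c_k>m$, its derivatives up to order $m$ are at most 2 there. So the series converges in $C^m$ near $a$. Hence $f$ is smooth and closed on $X$.

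Suppose that $\bar\partial w=f$ near $a$, with $w$ smooth. Choose $c\ge3$ so large that $w$ and its first two derivatives are bounded on $B(a,2\lambda/c)$. Then choose $\tau>0$ so that the derivatives of $w$ up to order $c+2$ are bounded on $B(a,\tau)$. The affine maps
$$j_k(y)=a+\sigma_k(y-\pi_ka)$$
satisfy $\pi_kj_k=\mathrm{id}$. For large $k$ with $c_k=c$, the map $j_k$ sends $B(1/c)$ into $B(a,2\lambda/c)$ and $B(1/(kc))$ into $B(a,\tau)$.

Let $w_k$ be the $F_k$-component of $2^kj_k^*w$. Then $\bar\partial w_k=f_k$ on $B(1/c)$, and so
$$4^k\le\|w_k\|_{2,1/c}+\|w_k\|_{c+2,1/(kc)}\le C2^k,$$
with $C$ independent of $k$. This is false for large $k$, and the theorem is proved. ∎

**Remark.** Summing the primitives $3^{-d}\chi\bar\partial\delta$ from (4.10), and omitting the terms for which $\pi_k^*f_k$ vanishes on the neighborhood in question, one sees that for each finite $m$ the form $f$ has a $C^m$ primitive near every point. The neighborhoods obtained in this way shrink as $m$ grows. So the obstruction in degree two concerns $C^\infty$ solutions, whereas the forms of Section 3 have no continuous solutions near the points of $E$.
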